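# Shock formation for multi-dimensional partially diffusive systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** The global theory of small solutions to symmetric hyperbolic–parabolic systems rests on the Shizuta–Kawashima condition (SK). We prove a converse in dimensions $2\le d\le4$. Suppose that (SK) fails, even in a single direction, on a characteristic family that is simple, genuinely nonlinear and extreme. Then some smooth compactly supported data, arbitrarily small in any given Sobolev space, lead to a shock in finite time. The blow-up is stable, and no symmetry is assumed.

For families that are not extreme we prove norm inflation. Hence (SK) is equivalent to nonlinear stability whenever the undamped modes are simple and genuinely nonlinear. Both results are false for $d\ge6$. As an application, small perturbations of a uniform magnetic field form shocks in three-dimensional inviscid resistive magnetohydrodynamics.

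## Introduction

We consider $n\times n$ systems

$$S^0(U)\partial_tU+S^\alpha(U)\partial_\alpha U-\partial_\alpha\big(Y^{\alpha\beta}(U)\partial_\beta U\big)=f(U,\nabla U),\qquad x\in\mathbb R^d,\ d\ge2,\tag{0.1}$$

in which the diffusion acts on some of the components only. The basic question is when the diffused components protect the others from shocks.

Kawashima [13] and Shizuta and Kawashima [17] found a sufficient condition, now called (SK): no eigenvector of the first order symbol lies in the kernel of the diffusion. Beauchard and Zuazua [6] related it to Kalman's rank condition. Crin-Barat and Danchin [10] used this relation to reach critical regularity for balance laws. Adogbo and Danchin [2] did the same for (0.1), and Adogbo [1] has since treated an $L^p$ framework.

Much less is known when (SK) fails. The positive results of [6, 8, 15, 16] concern undamped modes along which the nonlinearity degenerates. But in several dimensions (SK) must hold in *every* direction, and it may fail in just a few. For instance, resistivity does not damp sound waves that travel exactly along the magnetic field. If the bad directions form a null set, all finite energy solutions of the linearized system still decay. Moreover, the blow-up of plane waves says nothing about such data, since the speed of propagation is infinite. It is therefore not clear that so slight a failure of (SK) has any nonlinear consequence.

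We show that it does when $d\le4$, and that it need not when $d\ge6$.

Shock formation is classical for one-dimensional hyperbolic systems [11]. In several dimensions it has been proved for wave equations and compressible Euler flows [4, 7, 9, 14, 19], and for the fastest wave of certain multi-speed systems [18]. These proofs use the special structure of the equations and involve no diffusion. We know of no earlier result of this kind for the class (0.1). Ours also covers general symmetric hyperbolic systems.

Several of our tools come from those works. Characteristic coordinates go back to Alinhac [4] and Christodoulou [9]. Top order estimates that degenerate at a rate independent of the order are due to Christodoulou. The good unknown and the bounded monotone weight are Alinhac's [3, 5]. The scaling of the data is that of diffractive geometric optics [12]. The main new point is the control of a diffusion in coordinates that degenerate, uniformly over a very long time.

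Section 1 gives the assumptions and the strategy, and Section 2 the results. Shock formation is proved in Section 3, and the other two theorems in Section 4. Section 5 treats magnetohydrodynamics. Two elementary lemmas are in the Appendix.

**Notation.** Repeated indices $\alpha,\beta$ are summed from $1$ to $d$, and $x=(x_1,x')$. A bar denotes evaluation at the constant state $\bar U$.

## 1. Assumptions and approaches

### 1.1. Normal form

Write $U=(U^1,U^2)\in\mathbb R^{n_1}\times\mathbb R^{n_2}$, with $n_1\ge1$ and $n_2\ge0$. All coefficients are smooth near $\bar U$.

**Assumption D.**

- **(D1)** $S^0=\mathrm{diag}(S^0_{11},S^0_{22})$ is symmetric positive definite.
- **(D2)** The matrices $S^\alpha$ are symmetric.
- **(D3)** $Y^{\alpha\beta}=\mathrm{diag}(0,Z^{\alpha\beta})$ with ${}^TZ^{\alpha\beta}=Z^{\beta\alpha}$, and $\bar Z^{\alpha\beta}q_\beta\cdot q_\alpha\ge c\sum|q_\alpha|^2$ for all $q_1,\dots,q_d\in\mathbb R^{n_2}$.
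- **(D4)** $f=(f^1,f^2)$ is quadratic in $\nabla U^2$, with coefficients depending on $U$.

This is the normal form of [2], with two changes. Ellipticity is taken in symmetric, pointwise form; one may add a constant null Lagrangian to achieve this. Also, $f$ does not involve $\nabla U^1$, but $f^1$ need not vanish.

We use the following local theory [13]. If $U_0-\bar U\in H^\infty$ is small in $L^\infty$, there is a unique maximal solution with $U-\bar U\in C^\infty([0,T^*);H^\infty)$. It can be continued as long as $U-\bar U$ is small in $L^\infty$ and bounded in $H^s$ for some integer $s>d/2+2$.

### 1.2. Undamped modes

An *undamped mode* is a triple $(\omega,\lambda,r)$ such that

$$\omega\in\mathbb S^{d-1},\qquad 0\ne r\in\mathbb R^{n_1}\times\{0\},\qquad \omega_\alpha\bar S^\alpha r=\lambda\bar S^0r.$$

Condition (SK) says that there is none. The mode is called:

- *simple* if $\lambda$ is a simple eigenvalue of $(\bar S^0)^{-1}\omega_\alpha\bar S^\alpha$;
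- *genuinely nonlinear* if moreover $\nabla_U\lambda\cdot r\neq0$, in which case we normalize $\nabla_U\lambda\cdot r=1$;
- *extreme* if $\lambda$ is the largest eigenvalue. The smallest one reduces to this case on changing $\omega$ into $-\omega$.

Given a simple genuinely nonlinear mode, we rotate so that $\omega=e_1$, and translate so that $\bar U=0$. We multiply the system by a constant and make a block diagonal linear change of unknowns, so that $\bar S^0=\mathrm{Id}$ and $r$ is the first basis vector. Finally we pass to the frame moving with velocity $(r\cdot\bar S^\alpha r)_\alpha$. Assumption D is preserved, and

$$\ker\bar S^1=\mathbb Rr,\qquad r\cdot\bar S^\alpha r=0,\qquad \ell\cdot r=1,\quad\text{where }\ \ell\cdot U:=r\cdot(D\bar S^1\cdot U)r.\tag{1.1}$$

If the mode is extreme, $\bar S^1$ is negative definite on $r^\perp$. For $V\in\mathbb R^n$ we write $V^\parallel=V\cdot r$, and $V^\perp$ for the other components.

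### 1.3. Strategy

A wave $\varepsilon\phi(x_1,\nu x')r$ steepens in time $\varepsilon^{-1}$. Its frequencies make an angle of order $\nu$ with $\omega$, so it is damped and diffracted in time $\nu^{-2}$. Its Sobolev norms are of size $\varepsilon\nu^{-(d-1)/2}$. These norms can be small while $\nu^2\ll\varepsilon$ exactly when $d\le4$.

To follow the wave up to the singularity, we use coordinates adapted to the undiffused block, whose Jacobian $J$ tends to zero. All the other waves cross the compressed zone in the same direction, so a monotone weight controls them. A weight that is smooth in the new coordinates is too rough for the diffusion, while one that is smooth in $x$ is too weak for the commutators. We take a weight with slope $J^{1/3}+h$, where $h$ is slightly smaller than $\varepsilon^{1/4}$.

## 2. Main results

Fix $\phi(y,z)=\phi_1(y)\phi_2(z)$, for $(y,z)\in\mathbb R\times\mathbb R^{d-1}$, as follows.

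- $\phi_1\in C_c^\infty(-1,1)$ is odd, and $\min\phi_1'=\phi_1'(0)=-1$.
- $I=\{\phi_1'\le-1/2\}$ is an interval on which $\phi_1'''>0$.
- $\phi_2\in C_c^\infty$ takes values in $[0,1]$ and equals $1$ near $0$.

**Theorem 2.1.** *Let Assumption D hold, and let $(e_1,\lambda,r)$ be an undamped mode that is simple, genuinely nonlinear and extreme. There are $s_0,\varepsilon_0,C>0$ with the following property. Let $0<\varepsilon\le\varepsilon_0$, $\nu=\varepsilon^{21/32}$, and let $e_0\in H^\infty$ satisfy $\|e_0\|_{H^{s_0}}\le\varepsilon^{1/40}$. Then the solution with data*

$$U_0(x)=\bar U+\varepsilon\,(\phi\,r+e_0)(x_1,\nu x')$$

*has a finite lifespan $T^*$, with $|\varepsilon T^*-1|\le\varepsilon^{1/160}$. For $t<T^*$,*

$$\|U(t)-\bar U\|_{L^\infty}+\|\nabla U^2(t)\|_{L^\infty}\le C\varepsilon,\qquad C^{-1}\le(T^*-t)\|\nabla U^1(t)\|_{L^\infty}\le C.$$

*If $d\le4$ and $e_0=0$, then $U_0-\bar U\in C_c^\infty$ and $\|U_0-\bar U\|_{H^s}\le C_s\varepsilon^{1/64}$ for every $s$.*

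For a mode that is not extreme we obtain a weaker conclusion.

**Theorem 2.2.** *Let $2\le d\le4$ and Assumption D hold. Suppose that there is a simple genuinely nonlinear undamped mode. For all $s$ and $\vartheta>0$, there are data $U_0\in\bar U+C_c^\infty$ and a time $t<T^*$ such that*

$$\|U_0-\bar U\|_{\dot H^{-1}\cap H^s}\le\vartheta\qquad\text{and}\qquad\|\nabla U(t)\|_{L^2}\ge1/\vartheta.$$

Call $\bar U$ *stable* if smooth data that are small in $\dot B^{d/2-1}_{2,1}\cap\dot B^{d/2+1}_{2,1}$ give global solutions, whose norm in $\dot B^{d/2-1}_{2,1}\cap\dot B^{d/2}_{2,1}$ stays bounded by a constant times that of the data. By [2, Theorem 2.1], (SK) implies stability when $f^1=0$. For $2\le d\le4$ the latter space embeds in $\dot H^1$. Hence Theorem 2.2 gives the converse.

**Corollary 2.1.** *Let $2\le d\le4$, $n_2\ge1$, $f^1=0$ and Assumption D hold. Suppose that every undamped mode is simple and genuinely nonlinear. Then $\bar U$ is stable if and only if (SK) holds.*

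In high dimension, (SK) can be replaced by an integrability condition. With $\bar S^0=\mathrm{Id}$, set

$$\mathfrak m(\omega)=\min_{|V|=1}\sum_{i=0}^{n-1}\big|\omega_\alpha\omega_\beta\bar Y^{\alpha\beta}(\omega_\gamma\bar S^\gamma)^iV\big|^2,$$

where $\gamma$ is also summed. Condition (SK) means that $\mathfrak m$ never vanishes [6].

**Theorem 2.3.** *Let $d\ge5$ and Assumption D hold, and suppose that $1/\mathfrak m\in L^2(\mathbb S^{d-1})$. Let $s>d/2+4$ be an integer. Then smooth data that are small in $H^s$ give global solutions, with $\|U(t)-\bar U\|_{H^s}\le C\|U_0-\bar U\|_{H^s}$.*

**Remark 2.1.** Consider

$$\partial_tv+v\partial_1v+\mathrm{div}_{x'}w=0,\qquad\partial_tw-\partial_1w+\nabla_{x'}v=\Delta w,\qquad w\in\mathbb R^{d-1}.$$

Here (SK) fails only at $\omega=\pm e_1$, and $\mathfrak m(\omega)\ge c|\omega'|^2$. Theorem 2.1 applies, so small data blow up for $d\le4$. Theorem 2.3 applies for $d\ge6$, so small solutions are then global.

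**Remark 2.2.** We do not settle the case $d=5$, nor actual blow-up for modes that are not extreme, nor linearly degenerate modes. Our data are spread over $|x'|\lesssim\nu^{-1}$, and we make no claim about data that are small in weighted spaces.

## 3. Proof of Theorem 2.1

We assume (1.1). Put $\delta=1/20$ and $h=\nu^{2/5}$, so that

$$h^4=\nu^2/h=\varepsilon^{1+\delta},\qquad\varepsilon\le\nu\le h^2.\tag{3.1}$$

We shall choose, in this order, a large even integer $m$, small numbers $K,\kappa,\eta$, and finally $\varepsilon$. We put $k=3m/2$. The constants are of three kinds:

- $c$ and $C_0$ are independent of all these parameters;
- $C_m$ may depend on $m$;
- $C$ may depend on everything except $\varepsilon$ and time.

### 3.1. Characteristic coordinates

For small $U$ and $p=(0,p_2,\dots,p_d)$, let $\lambda(U,p)$ be the largest eigenvalue of $S^1_{11}-p_\alpha S^\alpha_{11}$ relative to $S^0_{11}$. It is simple, with a smooth eigenvector $\tilde r(U,p)$ normalized by $\tilde r\cdot r=1$. By (1.1),

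$$\lambda(U,p)=\ell\cdot U+O(|U|^2+|p|^2).$$

Fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Set $\partial'_1=0$ and $\partial'_\alpha=\nu\partial_{z_\alpha}$ for $\alpha\ge2$. We use the coordinates $x=(\Phi(t,y,z),z/\nu)$, where

$$\partial_t\Phi=\chi(y)\,\lambda\big(U(t,\Phi,z/\nu),p\big),\qquad p_\alpha=\partial'_\alpha\Phi,\qquad\Phi|_{t=0}=y.\tag{3.2}$$

For each $y$ this is a Hamilton–Jacobi equation. It has a smooth solution, with $\Phi-y\in H^\infty$, as long as $U$ is smooth, $p$ is small and $\Phi-y$ is bounded in $C^2$. Outside $\Sigma=\{|y|\le2\}$ we have $\Phi=y$.

Let $J=\partial_y\Phi$ and $\xi=e_1-p$. The original derivatives become

$$D_\alpha=\partial'_\alpha+\xi_\alpha J^{-1}\partial_y,\qquad D_t=\partial_t-(\partial_t\Phi)D_1.$$

Write $U=\varepsilon u$ and $u=(v,w)$, and put $q_\alpha=D_\alpha w$ and $\varphi_\alpha=Z^{\alpha\beta}q_\beta$. We identify $\varphi_\alpha$ with $(0,\varphi_\alpha)\in\mathbb R^n$. Define

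$$\mathcal P(V,P)=J(S^0D_tV+S^\alpha D_\alpha V-D_\alpha P_\alpha).$$

The system reads $\mathcal P(u,\varphi)=\varepsilon Jf$ with $f=f(\varepsilon u,q)$. Equivalently,

$$\mathcal A\,\partial_yu-\xi_\alpha\partial_y\varphi_\alpha+JN=0,\tag{3.3}$$

where

$$\mathcal A=\xi_\alpha S^\alpha-(\partial_t\Phi)S^0,\qquad N=S^0\partial_tu+S^\alpha\partial'_\alpha u-\partial'_\alpha\varphi_\alpha-\varepsilon f.$$

We also have

$$\partial_yw=Jq_1,\qquad q_\alpha=\partial'_\alpha w+\xi_\alpha q_1.\tag{3.4}$$

Set $\pi=(q,\varphi)$, $\zeta=(u^\perp,\pi)$ and $\partial=(\partial_t,\partial_y,\nabla_z)$. Let $\mathcal O_i$ denote any smooth matrix function of $(y;\varepsilon u,\varepsilon q,p,\nu)$ that vanishes to order $i$ in the last four arguments. The structure we need consists of four identities:

$$\mathcal A=\bar S^1+\mathcal O_1,\qquad r\cdot\mathcal Ar=(1-\chi)\varepsilon\,\ell\cdot u+\mathcal O_2,\tag{3.5}$$

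$$N^\perp=\partial_tu^\perp-\partial'_\alpha\varphi_\alpha+\mathcal O_1\cdot(\partial u,q),\tag{3.6}$$

$$N^\parallel=\mathcal O_1\cdot(\partial_tv^\perp,q)+\mathcal O_2\cdot\partial u+(1-\chi)J^{-1}\lambda\,\mathcal O_0\cdot\partial_yv,\tag{3.7}$$

$$\partial_y\zeta=J\mathcal O_0\cdot(\partial_tu^\perp,\pi,\partial'\pi)+(\mathcal O_1+J\mathcal O_1)\cdot\partial u.\tag{3.8}$$

The first two follow from (1.1) and (3.2).

For (3.7), the first block of (3.3) is $\mathcal A_{11}\partial_yv+J(\mathcal A_{12}q_1+N_1)=0$. Multiply it by $\tilde r/J$ and use

$$\mathcal A_{11}\tilde r=(1-\chi)\lambda S^0_{11}\tilde r,\qquad\tilde r=r+\mathcal O_1,\qquad\tilde r\cdot\mathcal A_{12}=\mathcal O_1.$$

For (3.8), the derivative $\partial_yw$ is given by (3.4). The other rows of the first block give $\partial_yv^\perp$, since $\bar S^1_{11}$ is invertible on $r^\perp$. Next, (3.4) implies $\partial_yq_\alpha=\xi_\alpha\partial_yq_1+J\partial'_\alpha q_1$. The second block of (3.3) then gives $\partial_yq_1$, since $\xi_\alpha\xi_\beta Z^{\alpha\beta}$ is invertible and $\mathcal A_{21}r=\mathcal O_1$.

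### 3.2. The bootstrap assumption

Write

$$u=\phi r+e,\qquad\Phi=\Phi^a+\tilde\Phi,\qquad\Phi^a=y+\varepsilon t\phi.$$

Then (3.2) becomes

$$\partial_t\tilde\Phi=\chi\,(\varepsilon\,\ell\cdot e+\mathcal O_2).\tag{3.9}$$

Define

$$\tau(t)=\inf J(t)\le1,\qquad a(t)=\max_{|\gamma|\le m/2+2}\|\partial^\gamma\zeta(t)\|_{L^\infty(\Sigma)}.$$

We assume that $U$ and $\Phi$ are smooth on $[0,T]$, that $\tau>0$ there, and that

$$\max_{|\gamma|\le m}\|\partial^\gamma(e,\pi,\tilde\Phi)\|_{L^\infty([0,T]\times\mathbb R^d)}\le\varepsilon^{\delta/8},\qquad\int_0^Ta^2\,dt\le1.\tag{H}$$

In particular $a\le\varepsilon^{\delta/8}$. By (3.8),

$$|\partial_y\zeta|\le C(Ja+\nu)\quad\text{on }\Sigma.\tag{3.10}$$

**Lemma 3.1.** *Under (H), the following hold.*

1. *$|\tau-(1-\varepsilon t)|\le\varepsilon^{\delta/8}$, and $1/2\le J\le2$ for $|y|\ge1$.*
2. *$|\partial_tJ|\le C_0\varepsilon$ and $\partial_tJ\le C_0\varepsilon J$.*
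3. *$\tau(s)\ge\frac15(\tau(t)+\varepsilon(t-s))$ for $s\le t$.*
4. *$|\nabla_{y,z}J|\le C_0\sqrt J$.*
5. *For each $(t,z)$ there is $y_*\in[-1,1]$ such that $J\ge c(\tau+|y-y_*|^2)$ for $|y|\le2$.*

*Proof.* We have $J=1+\varepsilon t\,\partial_y\phi+\partial_y\tilde\Phi$. This gives item 1, and also $\varepsilon T\le1+\varepsilon^{\delta/8}$.

By (3.9), $\partial_tJ=\varepsilon(\partial_y\phi+o(1))$. At a point where $J\le1/2$ at some time, we therefore have $\partial_tJ\le-\varepsilon/3$ at all times. This gives item 2, and item 3 when $\tau(s)\le1/2$. If $\tau(s)>1/2$, item 3 is trivial.

Item 4 holds for every nonnegative function with bounded Hessian.

Item 5 is trivial if $\min_yJ\ge1/4$. Otherwise $\varepsilon t\phi_2(z)\ge1/2$, so $J$ is uniformly convex on $I$, and $J\ge1/3$ outside the interior of $I$. Take for $y_*$ the minimum point. ∎

Item 3 implies

$$\int_0^t\varepsilon\tau^{-1}ds\le5\log\frac3{\tau(t)},\qquad\int_0^t\varepsilon\tau^{-1/2}ds\le C_0.\tag{3.11}$$

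Item 5 allows us to apply Lemma A.1 in the variable $y$.

### 3.3. The differentiated system

We differentiate with the fields $X=(\partial_t,\kappa\partial_y,\kappa\nabla_z)$, at two levels $j\in\{m-2,k\}$. Put $\psi_\gamma=J^{-1}X^\gamma\tilde\Phi$ if $j=k$, and $\psi_\gamma=0$ if $j=m-2$. For $|\gamma|\le j$ define

$$(V_\gamma,\Pi_\gamma)=\begin{cases}X^\gamma(e,\pi)&\text{if }|\gamma|<k,\\ X^\gamma(e,\pi)-\psi_\gamma\,\partial_y(u,\pi)&\text{if }|\gamma|=k.\end{cases}$$

Write $\Pi_\gamma=(Q_\gamma,P_\gamma)$, and let $W_\gamma$ be the second block of $V_\gamma$.

Integrals are taken with respect to $dy\,dz$ unless stated otherwise. With $\varpi=J^{1/3}+h$, set

$$\|g\|^2=\int J|g|^2,\qquad[g]^2=\int_\Sigma\varpi|g|^2.$$

The energy and the dissipation are

$$\mathcal E=\varepsilon^\delta+\sum_{|\gamma|\le j}\big(\|V_\gamma\|^2+\|\psi_\gamma\|^2\big)+\sum_{|\gamma|<j}\|\Pi_\gamma\|^2,\qquad\mathcal D=\sum_{|\gamma|\le j}\big([V_\gamma^\perp]^2+\|\Pi_\gamma\|^2\big).$$

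The symbol $\mathcal N$ denotes any quantity bounded by

$$C\big(\varepsilon\tau^{-1/2}+\varepsilon^{1+\delta/8}\tau^{-1}+a^2\big)\mathcal E.$$

For example, $\varepsilon^{1+\delta}$ and $\nu^2\tau^{-1}\mathcal E$ are of this type.

We use the pointwise majorants

$$\mathbf e=\sum_{|\gamma|\le j}(|X^\gamma e|+|\psi_\gamma|)+\sum_{|\gamma|<j}|X^\gamma\pi|,\qquad\mathbf u=\mathbf e+1_{\mathrm{supp}\,\phi},$$

$$\mathbf d=1_\Sigma\sum_{|\gamma|\le j}|X^\gamma u^\perp|,\qquad\mathbf p=\sum_{|\gamma|\le j}|X^\gamma\pi|,\qquad\mathbf t=1_\Sigma\Big(\sum_{|\gamma|<j}|X^\gamma\zeta|+\sum_{|\gamma|\le j}|W_\gamma|\Big).$$

From the definitions and (3.10),

$$\|\mathbf e\|^2\le C\mathcal E,\qquad\int\mathbf u^2\le C(1+\tau^{-1}\mathcal E),\qquad\|\mathbf t\|^2\le C_m\min(\mathcal E,\mathcal D),\tag{3.12}$$

$$\|\mathbf d+\mathbf p\|^2\le C_m\mathcal D+Ca^2\mathcal E,\qquad[\mathbf d]^2\le C_m\mathcal D+\mathcal N.\tag{3.13}$$

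**Products.** We expand all derivatives by the Leibniz and chain rules. A factor is called *high* if it is a derivative of order greater than $m-2$ of $e$, $\pi$ or $\nabla_{y,z}\tilde\Phi$. At most $k+1$ derivatives are distributed. So a monomial has at most one high factor, and its other factors then have order at most $m/2+2$. Factors that are not high are bounded, by (H).

Consequently, a derivative of a coefficient $\mathcal O_i$ contributes $C\nu^i$ if it contains no high factor. If it contains one, and $i\ge1$, it contributes $C\nu^{i-1}(\varepsilon+\nu J)\mathbf e$, provided no more than $k$ derivatives fall on $\tilde\Phi$. In that case any accompanying derivative of $\zeta$ is bounded by $a$ on $\Sigma$. A derivative of $\mathcal O_0$ contributes $C_m$, or $C(\varepsilon+\nu J)\mathbf e$ if it contains a high factor. When $j=m-2$, no coefficient contains a high factor.

For $\gamma'\neq0$, put $b_{\gamma'}=X^{\gamma'}J$ if $|\gamma'|\le m-2$, and $b_{\gamma'}=X^{\gamma'}\partial_y\Phi^a$ otherwise. Then $|X^{\gamma'}J-b_{\gamma'}|\le CJ\mathbf e$ for $|\gamma'|\le\min(j,k-1)$. The functions $b_{\gamma'}$ are supported in the interior of $\Sigma$. By (H), (3.2) and Lemma 3.1,

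$$\begin{aligned}&|b_{\gamma'}|+|Xb_{\gamma'}|\le C_m\kappa,\\&|b_{\gamma'}|\le C\varepsilon&&\text{if }X^{\gamma'}\text{ contains }\partial_t,\\&|b_{\gamma'}|\le C_0\kappa\sqrt J&&\text{if }X^{\gamma'}\text{ is a single spatial field.}\end{aligned}\tag{3.14}$$

**Lemma 3.2.** *Let $|\gamma|\le j$, and omit the index $\gamma$ from $V,W,Q,P,\psi$. Then*

$$\mathcal P(V,P)=F,\qquad JD_\alpha W=JQ_\alpha+\xi_\alpha R+JR'_\alpha,\qquad P_\alpha=Z^{\alpha\beta}Q_\beta+G_\alpha.$$

*Here $|R'|+|G|\le C\nu\mathbf e$, $R'_1=0$, and*

$$R=\sum_{0<\gamma'\le\gamma}\binom\gamma{\gamma'}b_{\gamma'}X^{\gamma-\gamma'}q_1+O(aJ\mathbf e).$$

*The source satisfies $|V\cdot F|\le|V|F_0+|V^\perp|F_1+C\nu1_\Sigma|W|\mathbf p$, where*

$$\begin{aligned}F_0&=C\big\{(\varepsilon+\nu a)J\mathbf e+\varepsilon J\mathbf p+\varepsilon^{1+\delta/8}\mathbf e+\nu^2\mathbf u+\nu(\mathbf d+\mathbf t)\big\}+C_0\,\varepsilon\,1_{|\gamma|=k}(|V|+|\psi|),\\F_1&=1_\Sigma\big\{C_m\kappa(\varpi\mathbf d+\mathbf t)+C\nu\mathbf u+CaJ\mathbf e\big\}.\end{aligned}$$

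*Proof.* Suppose first that $|\gamma|<k$. Applying $X^\gamma$ to (3.3) gives

$$\begin{aligned}-F={}&[X^\gamma,\mathcal A]\partial_yu-[X^\gamma,\xi_\alpha]\partial_y\varphi_\alpha+[X^\gamma,J]N\\&+J\big([X^\gamma,S^0]\partial_tu+[X^\gamma,S^\alpha]\partial'_\alpha u-\varepsilon X^\gamma f\big)+\mathcal P(X^\gamma\phi\,r,0).\end{aligned}$$

We take the five terms in turn.

- Outside $\Sigma$ we have $\mathcal A=S^1(\varepsilon u)$, and the first term is $O(\varepsilon J\mathbf e)$. On $\Sigma$ we use (3.5). The $\perp$ rows are $O(\nu\mathbf u)$. In the $\parallel$ row, the diagonal entry contributes $O(\varepsilon J\mathbf e+\nu^2\mathbf u)$, and the other entries contribute $O(\nu\mathbf d+(\varepsilon+\nu J)a\mathbf e)$.
- The second term is supported in $\Sigma$, lies in the second block, and is $O(\nu\mathbf p+\nu aJ\mathbf e)$.
- In the third term, (3.7) bounds the $\parallel$ row by the expression in braces in $F_0$. For the $\perp$ rows we use (3.6). By (3.14), the terms $b_{\gamma'}X^{\gamma-\gamma'}\partial_tu^\perp$ are at most $C_m\kappa\varpi\mathbf d$ if $|\gamma'|=1$, and at most $C_m\kappa\mathbf t$ if $|\gamma'|\ge2$. The terms containing $\partial'\varphi$ and no high derivative of $J$ are $O(\nu\mathbf p)$ and lie in the second block. The rest is $O(\nu\mathbf u+aJ\mathbf e)$.
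- The fourth term is $O(\varepsilon J(\mathbf e+\mathbf p)+\nu^2\mathbf u)$, since $\partial_tu=\partial_te$.
- By (1.1) and (3.5), the last term has a $\parallel$ row of size $O(\nu^2\mathbf u)$ and $\perp$ rows of size $O(\nu1_\Sigma\mathbf u)$.

Applying $X^\gamma$ to (3.4) and to $\varphi=Zq$ gives the other two identities, with

$$R=[X^\gamma,J]q_1,\qquad R'_\alpha=-[X^\gamma,\xi_\alpha]q_1,\qquad G_\alpha=[X^\gamma,Z^{\alpha\beta}]q_\beta.$$

Now let $|\gamma|=k$, and put $\theta=X^\gamma\tilde\Phi=J\psi$. The terms of $X^\gamma$(3.3) that contain $k+1$ derivatives of $\tilde\Phi$ are

$$\partial_y\theta\,N-(\partial_t\theta\,S^0+\partial'_\alpha\theta\,S^\alpha)\partial_yu+\partial'_\alpha\theta\,\partial_y\varphi_\alpha.$$

By (3.3), their sum equals $\theta\,\mathcal P(D_1u,D_1\varphi)-\mathcal P(\theta D_1u,\theta D_1\varphi)$. Passing to $(V,P)$ therefore deletes them from $-F$, and adds

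$$\theta\,\mathcal P(D_1u,D_1\varphi)=\psi J\big(\varepsilon\partial_yf-\partial_yS^0\,D_tu-\partial_yS^\alpha D_\alpha u\big).$$

This is at most $C_0\varepsilon|\psi|$. What remains of the coefficient $X^\gamma\mathcal A$ is

$$\varepsilon D\bar S^1\cdot X^\gamma e+\big\{\varepsilon X^\gamma\phi\,(D\bar S^1\cdot r-\mathrm{Id})-\partial'_\alpha X^\gamma\Phi^a\,\bar S^\alpha\big\}+O(\nu^2\mathbf u).$$

The first term yields the last term of $F_0$. The matrix in braces is $O(\nu)$, is supported in $\mathrm{supp}\,\phi$, and has zero $\parallel\parallel$ entry by (1.1). It is therefore estimated as before, and so are all the other terms.

Finally,

$$JD_\alpha(\theta q_1)=(\xi_\alpha\partial_y\theta+J\partial'_\alpha\theta)q_1+J\psi\,\partial_yq_\alpha.$$

This deletes the terms with $k+1$ derivatives of $\tilde\Phi$ from $R$ and $R'$. The function $G_\alpha$ acquires the extra term $-\psi(\partial_yZ^{\alpha\beta})q_\beta$, which is $O(\varepsilon\mathbf e)$. ∎

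### 3.4. Traces

The dissipation degenerates where $J$ is small. We compensate for this with the quantity

$$\mathcal T^2=\int\sup_y\mathbf t^2\,dz.$$

**Lemma 3.3.** *If $\kappa$ is small in terms of $m$, then*

$$\mathcal T^2\le C_m\mathcal D+\mathcal N,\qquad h^2\tau^{-1/2}\mathcal T^2\le\eta\mathcal D+\mathcal N.\tag{3.15}$$

*Proof.* Let $g$ be any of the functions that appear in $\mathbf t$. On $\Sigma$ we have

$$|\partial_yg|\le C_mJ(\mathbf d+\mathbf p)+C_m\kappa\mathbf t+CaJ\mathbf e+C\nu\mathbf u.$$

For $g=X^\gamma\zeta$ this follows from (3.8) and (3.14). For $g=W_\gamma$ it follows from $\partial_yW=JQ_1+R$.

Apply (A.2), integrate in $z$, and sum over $g$. By (A.1), $\int_{-2}^2\mathbf e\,dy\le C\tau^{-1/4}(\int J\mathbf e^2dy)^{1/2}$. Hence

$$\mathcal T^2\le C_m\|\mathbf t\|\big(\|\mathbf t\|+\|\mathbf d+\mathbf p\|\big)+C_m\kappa\mathcal T^2+C\mathcal T\big((a+\nu\tau^{-1/4})\mathcal E^{1/2}+\nu\big).$$

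We absorb the middle term and use (3.12), (3.13) and $\nu^2\le\varepsilon\mathcal E$. This gives

$$\mathcal T^2\le C_m\big(\min(\mathcal E,\mathcal D)\,\mathcal D\big)^{1/2}+C(a^2+\varepsilon\tau^{-1/2})\mathcal E.$$

The first inequality of (3.15) follows at once. For the second, use Young's inequality together with

$$h^4=\varepsilon^{1+\delta},\qquad h^2\tau^{-1/2}a^2\le h^4\tau^{-1}+a^2,\qquad\varepsilon h^2\le h^4.\qquad∎$$

### 3.5. Energy estimates

**Proposition 3.1.** *There is an integer $L$, independent of $m$, such that (H) implies*

$$\mathcal E(t)\le C\varepsilon^\delta\tau(t)^{-2L}\quad\text{if }j=k,\qquad\mathcal E(t)+\int_0^t\mathcal D\le C\varepsilon^\delta\tau(t)^{-\delta/10}\quad\text{if }j=m-2.$$

*Proof.* Define the weight

$$\mu=1+K\,\frac{\int_{-\infty}^y1_\Sigma\,\varpi\,dy'}{\int_{-2}^2\varpi\,dy'}.$$

Then $1\le\mu\le2$ and $\partial_y\mu\simeq K\varpi1_\Sigma$. By Lemma 3.1 and (A.1),

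$$|\partial_t\mu|\le C_0\varepsilon\tau^{-1/6},\qquad|\nabla_z\mu|\le C_01_\Sigma.$$

Multiply the first equation of Lemma 3.2 by $\mu V$ and integrate. The operator $D_\alpha$ is skew for the measure $J\,dy\,dz$. We obtain

$$\frac12\frac d{dt}\int\mu J\,V\cdot S^0V-\frac12\int\partial_y\mu\,V\cdot\mathcal AV+\int\mu J\,P_\alpha\cdot Q_\alpha=I_1+I_2+I_3+I_4,$$

where

$$\begin{aligned}I_1&=\frac12\int V\cdot\big(\partial_t(\mu JS^0)+\partial'_\alpha(\mu JS^\alpha)+\mu\,\partial_y\mathcal A\big)V,&I_2&=\int\mu V\cdot F,\\I_3&=-\int J(D_\alpha\mu)\,W\cdot P_\alpha,&I_4&=-\int\mu P_\alpha\cdot(\xi_\alpha R+JR'_\alpha).\end{aligned}$$

The mode is extreme, so $\bar S^1$ is negative definite on $r^\perp$. By (3.5) and (D3), the last two terms on the left add up to at least

$$c\big(K[V^\perp]^2+\|\Pi_\gamma\|^2\big)-\mathcal N.$$

We shall use two inequalities, which follow from $\varpi\ge h$, (3.1) and (A.1):

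$$C\nu\int_\Sigma|g_1||g_2|\le\eta[g_1]^2+C\varepsilon^{1+\delta}\int_\Sigma|g_2|^2,\tag{3.16}$$

$$\int\mathbf t|g|\le C_0\mathcal T\min\big([g],\ \tau^{-1/4}\|g\|\big).\tag{3.17}$$

**Estimate of $I_1$.** By (1.1), (3.5) and $\partial_tJ\le C_0\varepsilon J$, the integrand is at most

$$C(\varepsilon\tau^{-1/6}J+\nu^2)|V|^2+C\nu1_\Sigma|V^\perp||V|.$$

So (3.16) gives $I_1\le\eta\mathcal D+\mathcal N$.

**Estimate of $I_2$.** The first four terms of $F_0$ contribute at most $\eta\mathcal D+\mathcal N$. For $\nu^2\mathbf u$, this uses $\nu^2\le\varepsilon\mathcal E^{1/2}$.

The term $\nu(\mathbf d+\mathbf t)$ of $F_0$ and the term $\nu\mathbf u$ of $F_1$ are handled by (3.16), (3.12), (3.13) and (3.15). The rest of $F_1$ contributes at most

$$C_m\kappa([\mathbf d]+\mathcal T)[V^\perp]+Ca\mathcal E^{1/2}[V^\perp].$$

By (3.17) and (3.15),

$$C\nu\int_\Sigma|W|\mathbf p\le C\nu\tau^{-1/4}\mathcal T\|\mathbf p\|\le C_m\eta\mathcal D+\mathcal N.$$

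Altogether,

$$I_2\le C_m(\kappa+\eta)\mathcal D+\mathcal N+C_0\varepsilon\tau^{-1}1_{|\gamma|=k}\big(\|V\|^2+\|\psi\|^2\big).$$

**Estimate of $I_3$.** We have $|JD_\alpha\mu|\le C_0(K\varpi+\nu J)1_\Sigma$. By (A.1),

$$\int_{-2}^2\varpi^2J^{-1}dy\le C_0(1+h^2\tau^{-1/2}).$$

Hence (3.15) gives

$$\begin{aligned}I_3&\le C_0K(1+h\tau^{-1/4})\mathcal T\|P\|+C\nu\mathcal E^{1/2}\|P\|\\&\le C_0K^{1/2}\|P\|^2+C_m(K^{3/2}+\eta)\mathcal D+\mathcal N.\end{aligned}$$

**Estimate of $I_4$.** The term $R'$ and the remainder $O(aJ\mathbf e)$ in $R$ contribute at most $\eta\mathcal D+\mathcal N$. It remains to bound the integrals

$$\int\mu\,\xi_\alpha P_\alpha\cdot b_{\gamma'}X^{\gamma-\gamma'}q_1.$$

We use (3.14) and distinguish three cases.

- If $X^{\gamma'}$ contains $\partial_t$, then (3.17) gives the bound $C\varepsilon\tau^{-1/4}\mathcal T\|P\|$.
- If $X^{\gamma'}$ is a single spatial field, we get $C_0\kappa\mathcal T\|P\|$.
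- Otherwise $X^{\gamma'}$ is spatial and $|\gamma'|\ge2$. If $|\gamma|=k$, the part $\psi\,\partial_y\varphi$ of $P$ contributes $C(a+\nu\tau^{-1/4})\mathcal E^{1/2}\mathcal T$, by (3.10). In the part $X^\gamma\varphi$ we integrate by parts one spatial field. Both $\varphi$ and $q_1$ then carry at most $j-1$ derivatives, and we get $C_m\kappa\mathcal T^2$.

By (3.15), $I_4\le C_m(\kappa+\eta)\mathcal D+\mathcal N$.

We now sum over $\gamma$. We choose $K$ small in terms of $m$, and then $\kappa$ and $\eta$ small in terms of $K$ and $m$. This yields

$$\frac d{dt}\sum_\gamma\int\mu JV_\gamma\cdot S^0V_\gamma+cK\mathcal D\le\mathcal N+C_0\varepsilon\tau^{-1}\sum_{|\gamma|=k}\big(\|V_\gamma\|^2+\|\psi_\gamma\|^2\big).\tag{3.18}$$

The last sum is absent when $j=m-2$.

**The other parts of the energy.** For $|\gamma|<j$, Lemma 3.1 and (3.13) give

$$\frac d{dt}\|\Pi_\gamma\|^2\le C\varepsilon\mathcal E+2\|\mathbf p\|^2\le C_m\mathcal D+\mathcal N.\tag{3.19}$$

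If $j=k$ and $|\gamma|\le k$, then by (3.9) the function $\theta=J\psi_\gamma$ satisfies

$$\partial_t\theta-\chi\,\partial_{p_\alpha}\lambda\,\partial'_\alpha\theta=\varepsilon\chi\,\ell\cdot X^\gamma e+O(\varepsilon J\mathbf e+\nu^2\mathbf u).$$

Multiply by $\psi_\gamma$ and integrate. Since $\partial_p\lambda=\mathcal O_1$, the transport term contributes $O(\nu^2)\int\psi_\gamma^2$. Since $|\partial_tJ|\le C_0\varepsilon$, we obtain

$$\frac d{dt}\|\psi_\gamma\|^2\le C_0\varepsilon\tau^{-1}\big(\|V_\gamma\|^2+\|\psi_\gamma\|^2\big)+\mathcal N.\tag{3.20}$$

Add (3.18), the inequalities (3.20), and a small multiple of the inequalities (3.19). We obtain a functional $\tilde{\mathcal E}$, equivalent to $\mathcal E$, such that

$$\frac d{dt}\tilde{\mathcal E}+\frac{cK}2\mathcal D\le\Big(C_0\varepsilon\tau^{-1}1_{j=k}+C\big(\varepsilon\tau^{-1/2}+\varepsilon^{1+\delta/8}\tau^{-1}+a^2\big)\Big)\tilde{\mathcal E}.$$

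The constant $C_0$ does not depend on $m$. Indeed, the singular term for each $\gamma$ involves only $V_\gamma$ and $\psi_\gamma$, and their coefficients in $\tilde{\mathcal E}$ do not depend on $m$.

It remains to bound the initial energy. By (3.3)–(3.5) and (3.9), every term in $\partial_te$ and $\partial_t\tilde\Phi$ either contains $e$ or $\pi$, or carries a factor $\mathcal O_1$. Take $s_0=2k+d+2$. Induction on the number of time derivatives then gives

$$\|\partial^\gamma(e,\pi,\tilde\Phi)(0)\|_{L^2\cap L^\infty}\le C\varepsilon^{\delta/2}\qquad\text{for }|\gamma|\le k.\tag{3.21}$$

Thus $\mathcal E(0)\le C\varepsilon^\delta$. Gronwall's lemma, (3.11) and (H) complete the proof. ∎

### 3.6. Conclusion

**Improving (H).** Proposition 3.1, Hardy's inequality (A.3) and Sobolev embedding give

$$\|\partial^\gamma(e,\pi,\tilde\Phi)(t)\|_{L^\infty}\le C\varepsilon^{\delta/2}\tau^{-L}\qquad\text{for }|\gamma|\le k-d-2,$$

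$$\|\partial^\gamma(e,\pi)(t)\|_{L^\infty}\le C\varepsilon^{\delta/2}\tau^{-\delta/20}\qquad\text{for }|\gamma|\le m-d-4.$$

If $T\le1$, then $\tau\ge1/2$. The first estimate then improves both parts of (H).

Let $T\ge1$. Lemma A.2 removes the singular factors. On $[0,T]\times\mathbb R^d$ it gives

$$\|(e,\pi,\tilde\Phi)\|_{C^{m_2}}\le C\varepsilon^{-L},\qquad\|(e,\pi)\|_{C^{m_1}}\le C\varepsilon^{\delta/3},$$

where $m_2=k-d-3-L$ and $m_1=m-d-5$. Integrating (3.9) over a time at most $2/\varepsilon$ gives $\|\tilde\Phi\|_{C^{m_1}}\le C\varepsilon^{\delta/3}$ as well.

We interpolate between $C^{m_1}$ and $C^{m_2}$, with a constant independent of $T\ge1$:

$$\|(e,\pi,\tilde\Phi)\|_{C^m}\le C\varepsilon^{(1-\vartheta)\delta/3-L\vartheta},\qquad\vartheta=\frac{d+5}{m/2+2-L}.$$

Since $L$ does not depend on $m$, we can fix $m$ so large that the exponent exceeds $\delta/4$. This improves the first part of (H).

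For the second part, (A.3) and Sobolev embedding on $\Sigma$ give $a^2\le C\mathcal D$ at the level $j=m-2$, for $m$ large. Moreover $\tau(T-1)\ge\varepsilon/5$, by Lemma 3.1. Hence

$$\int_0^Ta^2\le\int_0^{T-1}a^2+\varepsilon^{\delta/4}\le C\varepsilon^{9\delta/10}+\varepsilon^{\delta/4}\le\frac12.$$

**Blow-up.** By (3.21), the bootstrap assumptions hold for small $T$. Let $T_1$ be the supremum of the times for which they hold. By Lemma 3.1, $T_1\le2/\varepsilon$.

Suppose that $\inf_{t<T_1}\tau>0$. Then Proposition 3.1 and (H) bound $U$ in $H^m$ and $\Phi-y$ in $C^2$. Both can be continued beyond $T_1$. The assumptions persist there, since we have improved them. This contradicts the definition of $T_1$.

So, by item 3 of Lemma 3.1, $\tau(t)\to0$ as $t\to T_1$. Items 1–3 then give

$$|\varepsilon T_1-1|\le\varepsilon^{\delta/8},\qquad\tau(t)\simeq\varepsilon(T_1-t).$$

By (H), $|U|+|\nabla U^2|\le C\varepsilon$ and $|\nabla U^1|\le C\varepsilon/\tau$. On the other hand,

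$$\partial_{x_1}U^\parallel=\varepsilon J^{-1}(\partial_y\phi+o(1)).$$

If $\tau\le1/2$, we evaluate this at a minimum point of $J$, where $\partial_y\phi\le-1/3$. Otherwise we evaluate it at $(y,z)=0$. In both cases $\|\nabla U^1\|_{L^\infty}\ge c\varepsilon/\tau$. Hence $T^*=T_1$, and the stated bounds hold.

Finally, if $e_0=0$ and $d\le4$, then $\|U_0\|_{H^s}\le C_s\varepsilon\nu^{-3/2}=C_s\varepsilon^{1/64}$. ∎

## 4. Proofs of Theorems 2.2 and 2.3

### 4.1. Norm inflation

Assume (1.1). We work in the variables $(x_1,z)=(x_1,\nu x')$, and write $U=\varepsilon u$. Let $\sigma(t',x_1,z)$ solve Burgers' equation

$$\partial_{t'}\sigma+\sigma\partial_1\sigma=0,\qquad\sigma|_{t'=0}=\phi.$$

For $t'<1$ it is smooth and compactly supported, with zero mean in $x_1$. Since $\phi_2=1$ near $0$,

$$\|\partial_1\sigma(t')\|_{L^2}^2=\int\frac{(\partial_y\phi)^2}{1+t'\partial_y\phi}\,dy\,dz\longrightarrow\infty\qquad\text{as }t'\to1.\tag{4.1}$$

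Fix $t_0<1$ and restrict to $t'=\varepsilon t\le t_0$. Set

$$H=\frac\varepsilon2\big((D\bar S^1\cdot r)r-r\big)\sigma^2+\nu\sum_{\alpha\ge2}\bar S^\alpha r\int_{-\infty}^{x_1}\partial_{z_\alpha}\sigma.$$

This function is smooth and compactly supported. It is orthogonal to $r$, by (1.1).

For every real $\varrho$, the matrix $\bar S^1-i\varrho\bar Y^{11}$ maps $r^\perp$ to itself and is invertible there. Indeed, let $V$ be in its kernel. Taking the imaginary part of the Hermitian product with $V$ gives $\varrho\bar Y^{11}V=0$, and so $\bar S^1V=0$.

The inverse is rational in $\varrho$ and has no real pole, so it grows at most polynomially. We can therefore solve $(\bar S^1-\bar Y^{11}\partial_1)u_1=-H$, with $u_1=O(\varepsilon+\nu)$ in every $H^s$. The function $u^a=\sigma r+u_1$ then solves the equation for $u$ up to an error $O((\varepsilon+\nu)^2)$ in every $H^s$.

Let $u$ be the solution with data $\phi r$. Put $\tilde u=u-u^a$, with second block $\tilde w$, and fix an integer $s>d/2+2$. We perform the usual $H^s(dx_1dz)$ energy estimate. The constant coefficient first order part is skew. Every commutator, and every other nonlinear term, carries a factor $\varepsilon$. So, as long as $\|\tilde u\|_{H^s}\le1$, an equivalent norm satisfies

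$$\frac d{dt}\|\tilde u\|_{H^s}^2+c\|(\partial_1,\nu\nabla_z)\tilde w\|_{H^s}^2\le C\varepsilon\|\tilde u\|_{H^s}^2+C(\varepsilon+\nu)^2\|\tilde u\|_{H^s},$$

uniformly in $\nu\le1$. If $\nu^2/\varepsilon$ is small, the solution thus exists up to time $t_0/\varepsilon$, and

$$\|\tilde u\|_{H^s}\le C(\varepsilon+\nu+\nu^2/\varepsilon).$$

Choose $\nu$ by $\varepsilon\nu^{-(d-1)/2}=\vartheta'$, with $\vartheta'$ fixed. Since $d\le4$, we have $\nu^2/\varepsilon\to0$ as $\varepsilon\to0$. Since $\phi_1$ has zero mean, the data have norm at most $C_s\vartheta'$ in $\dot H^{-1}\cap H^s(dx)$. Moreover,

$$\|\partial_1U(t_0/\varepsilon)\|_{L^2(dx)}\longrightarrow\vartheta'\|\partial_1\sigma(t_0)\|_{L^2}\qquad\text{as }\varepsilon\to0.$$

We take $\vartheta'$ small, then $t_0$ close to $1$ using (4.1), and finally $\varepsilon$ small. This proves Theorem 2.2. ∎

### 4.2. High dimensions

Take $\bar U=0$. We use the Lyapunov functional of Beauchard and Zuazua, in the form given in [2, Lemma 1.1]. It shows that the linearized semigroup $E(t)$ satisfies

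$$|\widehat{E(t)F}(\xi)|\le C\exp\big(-ct\min(1,|\xi|^2)\,\mathfrak m(\xi/|\xi|)\big)\,|\hat F(\xi)|.$$

Since $d\ge5$, $s>d/2+4$ and $1/\mathfrak m\in L^2$, the Cauchy–Schwarz inequality gives

$$\int_0^\infty\|E(t)F\|_{W^{2,\infty}}dt\le C\int\frac{(1+|\xi|^2)|\hat F(\xi)|}{\min(1,|\xi|^2)\,\mathfrak m}\,d\xi\le C\|F\|_{H^{s-2}}.$$

While $\|U\|_{H^s}$ is small, the nonlinear terms are bounded in $H^{s-2}$ by $C\|U\|_{W^{2,\infty}}\|U\|_{H^s}$. Put $A(T)=\int_0^T\|U\|_{W^{2,\infty}}dt$. Duhamel's formula and the usual energy estimate give

$$A(T)\le C\|U_0\|_{H^s}+CA(T)\sup_{[0,T]}\|U\|_{H^s},\qquad\sup_{[0,T]}\|U\|_{H^s}\le C\|U_0\|_{H^s}e^{CA(T)}.$$

A continuity argument proves Theorem 2.3. ∎

## 5. Application to the MHD system

Consider the magnetohydrodynamic system of [2, Section 5] in $\mathbb R^3$. We keep a smooth resistivity $\eta(\rho,\theta)>0$, but remove viscosity and heat conduction:

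$$\begin{cases}\partial_t\rho+\mathrm{div}(\rho u)=0,\\\rho(\partial_tu+u\cdot\nabla u)+\nabla p=\mathrm{curl}\,B\times B,\\\rho e_\theta(\partial_t\theta+u\cdot\nabla\theta)+\theta p_\theta\,\mathrm{div}\,u=\eta|\mathrm{curl}\,B|^2,\\\partial_tB-\mathrm{curl}(u\times B)+\mathrm{curl}(\eta\,\mathrm{curl}\,B)=0,\qquad\mathrm{div}\,B=0.\end{cases}\tag{5.1}$$

Here $p_\rho>0$ and $e_\theta>0$. The sound speed and the Alfvén speed are given by

$$c^2=p_\rho+\frac{\theta p_\theta^2}{\rho^2e_\theta},\qquad c_A^2=\frac{|B|^2}\rho.$$

We assume that $\bar U=(\bar\rho,0,\bar\theta,\bar B)$, with $\bar B\ne0$, satisfies

$$c+\rho c_\rho+\frac{\theta p_\theta}{\rho e_\theta}\,c_\theta\ne0.\tag{5.2}$$

This holds for every polytropic gas.

On the torus, a Diophantine magnetic field is known to prevent shocks in a related inviscid model with heat conduction [20]. For (5.1) in the whole space, the field does not stabilize the flow.

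**Theorem 5.1.** *Assume (5.2). If $\bar c_A<\bar c$, there are smooth compactly supported perturbations of $\bar U$, arbitrarily small in any given $H^s$, with $B_0\equiv\bar B$, whose solution forms a shock in finite time. The gradient of $(\rho,u,\theta)$ blows up like $(T^*-t)^{-1}$, while $B$ stays uniformly Lipschitz. If $\bar c_A>\bar c$, the conclusion of Theorem 2.2 holds.*

*Proof.* Add $u\,\mathrm{div}B-\nabla(\eta\,\mathrm{div}B)$ to the left side of the induction equation. Then $D=\mathrm{div}B$ solves

$$\partial_tD+\mathrm{div}(uD)=\Delta(\eta D),$$

so the constraint is propagated.

Multiply the four equations by $p_\rho/\rho$, $1$, $1/\theta$ and $1$ respectively. We obtain a system (0.1) with $U^1=(\rho,u,\theta)$ and $U^2=B$, which satisfies (D1), (D2) and (D4).

The diffusion is associated with the form $\eta(|\mathrm{curl}B|^2+|\mathrm{div}B|^2)$. Adding the constant null Lagrangian $\bar\eta(\partial_\alpha B_\beta\partial_\beta B_\alpha-|\mathrm{div}B|^2)$ does not change the operator. At $\bar U$ it turns the form into $\bar\eta|\nabla B|^2$. So (D3) holds.

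In the direction $\omega=\bar B/|\bar B|$, the eigenvalues are $\pm\bar c$ and the double eigenvalues $\pm\bar c_A$ and $0$. An eigenvector for $\bar c$ is

$$\Big(\rho,\ c\,\omega,\ \frac{\theta p_\theta}{\rho e_\theta},\ 0\Big),$$

evaluated at $\bar U$. It has no magnetic component, so the mode is undamped. It is simple if $\bar c_A\ne\bar c$, genuinely nonlinear by (5.2), and extreme if $\bar c_A<\bar c$. Theorems 2.1 and 2.2 apply, and their data (with $e_0=0$) satisfy $B_0\equiv\bar B$. ∎

## Appendix. Some inequalities

**Lemma A.1.** *Suppose that $c(\tau+|y-y_*|^2)\le J(y)\le C_0$ on $[-2,2]$, with $|y_*|\le1$ and $0<\tau\le1$. Then, with integrals over $[-2,2]$,*

$$\int J^{-1/3}\lesssim1,\qquad\int J^{-2/3}\lesssim\tau^{-1/6},\qquad\int J^{-1}\lesssim\tau^{-1/2},\tag{A.1}$$

$$\sup|g|^2\lesssim\int J|g|^2+\int|g||g'|,\tag{A.2}$$

$$\int|g|^2\lesssim\int J(|g|^2+|g'|^2).\tag{A.3}$$

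*Proof.* The bounds (A.1) follow by direct integration. On $3/2\le|y|\le2$ we have $J\gtrsim1$. Comparing $|g|^2$ with its mean over that set gives (A.2).

For (A.3), write

$$\int|g|^2=\big[(y-y_*)|g|^2\big]_{-2}^2-2\int(y-y_*)\,g\cdot g'.$$

The boundary terms are bounded by the squared $H^1$ norm on $3/2\le|y|\le2$. For the last term, use $|y-y_*|\lesssim\sqrt J$ and Young's inequality. ∎

**Lemma A.2.** *Let $\tau$ be as in Lemma 3.1, and let $i_0$ be an integer with $i_0>b\ge0$. If $|\partial_t^ig|\le A\tau^{-b}$ on $[0,T]$ for all $i\le i_0$, then $|g|\le CA\varepsilon^{-b}$ on $[0,T]$.*

*Proof.* For $t\le1$ we have $\tau\ge1/2$. For $t\ge1$, Taylor's formula at $t-1$ and the bound $\tau(s)\ge\varepsilon(t-s)/5$ give

$$|g(t)|\le CA\varepsilon^{-b}\Big(1+\int_{t-1}^t(t-s)^{i_0-1-b}ds\Big).\qquad∎$$

## References

[1] J.-P. Adogbo, Global existence for viscous systems of conservation laws in $L^p$ framework, arXiv:2610.03011.

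[2] J.-P. Adogbo, R. Danchin, Global existence for multi-dimensional partially diffusive systems, arXiv preprint, 2025.

[3] S. Alinhac, Existence d'ondes de raréfaction pour des systèmes quasi-linéaires hyperboliques multidimensionnels, *Comm. PDE* 14 (1989).

[4] S. Alinhac, Blowup of small data solutions for a quasilinear wave equation in two space dimensions, *Ann. of Math.* 149 (1999).

[5] S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I, *Invent. Math.* 145 (2001).

[6] K. Beauchard, E. Zuazua, Large time asymptotics for partially dissipative hyperbolic systems, *Arch. Ration. Mech. Anal.* 199 (2011).

[7] T. Buckmaster, S. Shkoller, V. Vicol, Formation of point shocks for 3D compressible Euler, *Comm. Pure Appl. Math.* 76 (2023).

[8] C. Burtea, T. Crin-Barat, J. Tan, Pressure-relaxation limit for a one-velocity Baer–Nunziato model to a Kapila model, *Math. Models Methods Appl. Sci.* 33 (2023).

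[9] D. Christodoulou, *The Formation of Shocks in 3-Dimensional Fluids*, EMS, 2007.

[10] T. Crin-Barat, R. Danchin, Partially dissipative hyperbolic systems in the critical regularity setting: the multi-dimensional case, *J. Math. Pures Appl.* 165 (2022).

[11] F. John, Formation of singularities in one-dimensional nonlinear wave propagation, *Comm. Pure Appl. Math.* 27 (1974).

[12] J.-L. Joly, G. Métivier, J. Rauch, Diffractive nonlinear geometric optics with rectification, *Indiana Univ. Math. J.* 47 (1998).

[13] S. Kawashima, *Systems of a hyperbolic–parabolic composite type, with applications to the equations of magnetohydrodynamics*, PhD thesis, Kyoto, 1983.

[14] J. Luk, J. Speck, Shock formation in solutions to the 2D compressible Euler equations in the presence of non-zero vorticity, *Invent. Math.* 214 (2018).

[15] C. Mascia, R. Natalini, On relaxation hyperbolic systems violating the Shizuta–Kawashima condition, *Arch. Ration. Mech. Anal.* 195 (2010).

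[16] P. Qu, Y. Wang, Global classical solutions to partially dissipative hyperbolic systems violating the Kawashima condition, *J. Math. Pures Appl.* 109 (2018).

[17] Y. Shizuta, S. Kawashima, Systems of equations of hyperbolic–parabolic type with applications to the discrete Boltzmann equation, *Hokkaido Math. J.* 14 (1985).

[18] J. Speck, Shock formation for 2D quasilinear wave systems featuring multiple speeds, *Ann. PDE* 4 (2018).

[19] J. Speck, G. Holzegel, J. Luk, W. Wong, Stable shock formation for nearly simple outgoing plane symmetric waves, *Ann. PDE* 2 (2016).

[20] J. Wu, F. Xu, X. Zhai, Magnetic stabilization of compressible flows: global existence in 3D inviscid non-isentropic MHD equations, arXiv:2507.00888.
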